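# Soliton resolution without symmetry and sharp energy growth for defocusing waves with a static or time-periodic potential

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the defocusing wave equation on $\mathbb R^3$ with a decaying time-periodic potential and power $3<p\le5$. With no symmetry or size restriction, every solution of bounded energy converges locally to the set of periodic solutions. For $p=5$ the convergence holds in the energy norm after a free wave is subtracted. For static potentials this settles the nonradial problem left open by Jia, Liu, Schlag and Xu. For compactly supported potentials we replace the polynomial energy bound of Petkov and Tzvetkov by a linear bound and show that it is optimal. For generic linearly unstable potentials, the energy of a generic solution tends to infinity.

## 1. Introduction

Consider real solutions of
$$\Box u+q(t,x)u+|u|^{p-1}u=0,\qquad \Box=\partial_t^2-\Delta,\quad x\in\mathbb R^3,\quad 3\le p\le5. \tag{1}$$
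The potential is continuous and $T$-periodic in $t$, and $|q|\le C\langle x\rangle^{-\beta}$ with $\beta>2$. Static potentials are included. Write $\partial=\nabla_{t,x}$, $\vec u=(u,u_t)$, $\mathcal H=\dot H^1\times L^2$, $\mathcal E=(\dot H^1\cap L^{p+1})\times L^2$, and
$$E(t)=\int\Big(\tfrac12|\partial u|^2+\tfrac1{p+1}|u|^{p+1}\Big)dx .$$
Solutions have data in $\mathcal E$ unless stated otherwise.

### Previous results

*Periodic potentials.* Colombini, Petkov and Rauch [CPR] found smooth compactly supported $q\ge0$ for which linear waves grow exponentially. For smooth compactly supported $q\ge 0$ and $3\le p<5$, Petkov and Tzvetkov [PT] proved $E(t)=O(t^{(p+1)/(p-1)})$. They also showed that linear instability implies nonlinear instability. Their work leaves open whether the energy can actually grow. They also remark that they know no nonzero solution bounded in $H^1\times L^2$.

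*Static potentials.* For $p=5$, $\beta>2$, and radial potential and data, Jia, Liu and Xu [JLX] proved convergence to the set of steady states modulo a free wave; see also [JLSX1]. Jia, Liu, Schlag and Xu [JLSX2] described the nonradial solutions that scatter to a given steady state. They left the behaviour of general, and even of generic, nonradial solutions open, noting that no effective monotonicity formula was known.

*No potential.* For the focusing equation $\Box u=u^5$, Chen, Holmer and Shen [CHS] recently obtained nonradial resolution of bounded global solutions along a subsequence of any sequence of times. They also classified the solutions with the compactness property. Our rigidity result is in the same spirit, but allows time-dependent coefficients and noncritical powers. We do not use their results.

### New results

Let $\mathcal P$ be the set of $T$-periodic finite-energy solutions of (1).

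**Theorem 1 (resolution).** *Let $3<p\le5$ and $\beta>(9-p)/2$. Let $u$ be a solution with $\sup_{t\ge0}E(t)<\infty$.*

*(a) For every $K$,*
$$\lim_{t\to\infty}\ \inf_{U\in\mathcal P}\Big(\|u(t)-U(t)\|_{L^{p+1}(\mathbb R^3)}+\|\partial u(t)-\partial U(t)\|_{L^2(|x|<K)}\Big)=0 .$$

*(b) If $p=5$, there is a finite-energy free wave $u_L$ such that*
$$\lim_{t\to\infty}\ \inf_{U\in\mathcal P}\|\vec u(t)-\vec u_L(t)-\vec U(t)\|_{\mathcal H}=0 .$$

*(c) If $q$ is static, every solution has bounded energy and $\mathcal P$ is the set of steady states.*

For $p=5$ the hypothesis is exactly $\beta>2$. So Theorem 1 removes radial symmetry from [JLX] for their full range of decay rates.

It also determines the generic behaviour. By [JLSX2, Theorem 1.1], for an open dense set of static potentials there are finitely many steady states. The data scattering to a stable one form an open set, and those scattering to an unstable one form a $C^1$ manifold of positive codimension. By Theorem 1 and continuity in time, **for these potentials every solution scatters to a single steady state, and an open dense set of data scatters to stable ones.**

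**Theorem 2 (sharp growth).** *Let $3\le p\le5$, and let $q=0$ for $|x|\ge\rho$.*

*(a) There are constants $C_K$ and $C$, independent of the solution, such that*
$$\limsup_{t\to\infty}\int_{|x|<K}\big(|\partial u|^2+|u|^{p+1}\big)dx\le C_K,\qquad \limsup_{t\to\infty}\frac{E(t)}t\le C .$$

*(b) Either $E$ is bounded on $[0,\infty)$, or $E(t)\to\infty$.*

*(c) There is a nonzero solution bounded in $H^1\times L^2$ for $t\ge0$.*

*(d) For each $p$ there are a smooth periodic $q\ge0$, compactly supported in $x$, and data in $H^1\times L^2$, such that $\liminf_{t\to\infty} E(t)/t>0$.*

Let $\mathcal Q$ be the class of potentials in [PT]: smooth, nonnegative, $T$-periodic and supported in $|x|\le\rho$. With the $C^\infty$ topology it is a complete metric space. Call $q$ *unstable* if the period map of $\Box+q$ on $\mathcal H$ has an eigenvalue of modulus greater than 1. That map is a compact perturbation of a unitary operator, so instability is an open condition. It occurs for suitable $T,\rho$ by [CPR].

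**Theorem 3 (generic growth).** *Let $3<p\le5$. For a residual set of $q\in\mathcal Q$ the following hold.*

*(a) $\mathcal P=\{0\}$. Hence every solution either decays locally (and scatters, if $p=5$), or has $E(t)\to\infty$.*

*(b) If $q$ is unstable, then $E(t)\to\infty$ for a dense $G_\delta$ set of data, both in $\mathcal E$ and in $H^1\times L^2$.*

Theorems 1 and 3 do not cover $p=3$. We claim neither energy-norm scattering for $p<5$ nor a rate in Theorem 3(b).

### Method

There are two main ingredients.

The first is a monotonicity formula for the incoming energy, with a weight whose scale shrinks in time. It gives compactness and spatial decay. The multiplier belongs to the family used by Dafermos–Rodnianski [DR] and Shen [Sh], and the compactness argument follows Ball's energy method [Ba].

The second is a rigidity theorem: a solution that does not radiate inherits every time period of the potential. We prove infinite-order decay of time differences, in the spirit of Alexakis–Schlue [ASc]. We then apply a Carleman estimate of the type introduced by Alexakis–Shao [AS].

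### Standard facts

We use the Strichartz estimates in $L^5_tL^{10}_x$ and $L^4_tL^{12}_x$ with sources in $L^1_tL^2_x$, and the inequality
$$\|v\|_{L^5L^{10}}^5\le\|v\|_{L^\infty L^6}\|v\|_{L^4L^{12}}^4. \tag{2}$$

**(F1)** Equation (1) is globally well posed in $\mathcal E$ and in $H^1\times L^2$, with $u\in L^4_{\rm loc}L^{12}$. On a bounded time interval, $E$ and $\|u\|_{L^4L^{12}}$ are bounded in terms of the length of the interval and the energy at one time. For $p<5$ this is the usual subcritical theory. For $p=5$ it follows from [JLX, Lemma 2.2], which rests on [BG]: on any time interval, the Strichartz norms of a solution of $\Box u+au+u^5=0$ are bounded in terms of the initial energy and $\|a\|_{L^1L^3\cap L^{5/4}L^{5/2}}$.

In particular $\Box u\in L^1_{\rm loc}L^2$, so the multiplier identities below are justified by mollification.

**(F2)** (Friedlander's radiation field; [DKM2, Theorem 2.1].) There is a linear isometry $w\mapsto G_w$ from finite-energy free waves onto $L^2(\mathbb R\times S^2)$ such that
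$$\lim_{t\to+\infty}\|\partial w(t)\|_{L^2(|x|>t-s)}=\|G_w\|_{L^2((-\infty,s)\times S^2)} .$$

**(F3)** ([DKM1].) A finite-energy free wave satisfies $\|\partial w(t)\|^2_{L^2(|x|>|t|)}\ge\frac12\|\partial w(0)\|_2^2$ for all $t\ge0$ or for all $t\le0$.

## 2. Monotonicity and compactness

Let $r=|x|$ and $\hat x=x/r$, and let $\nabla_\perp$ be the angular part of the gradient. Put
$$Lu=u_t+u_r+\frac ur,\qquad \underline Lu=u_t-u_r-\frac ur,$$
$$e_1=\tfrac12(Lu)^2,\quad e_2=\tfrac12|\nabla_\perp u|^2,\quad e_3=\tfrac{|u|^{p+1}}{p+1},\quad e=e_1+e_2+e_3,$$
$$j=(e_2+e_3-e_1)\hat x-Lu\,\nabla_\perp u .$$
The function $\psi=ru$ solves $\psi_{tt}-\psi_{rr}-r^{-2}\Delta_{S^2}\psi+r^{1-p}|\psi|^{p-1}\psi=-q\psi$. Multiplying by $\psi_t+\psi_r$ gives, for $x\ne0$,
$$\partial_te+\operatorname{div}j+\frac{2e_2+(p-1)e_3}{r}=-qu\,Lu. \tag{3}$$
Since $|j-e_3\hat x|=e_1+e_2$, every unit vector $\nu$ satisfies
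$$e+j\cdot\nu\ge(1+\hat x\cdot\nu)e_3. \tag{4}$$

Fix $1<\gamma<2$ and $c_0=(2-\gamma)/4$. For a positive affine function $R(t)$ with $|R'|\le c_0$, set $f=\min(1,r/R(t))^\gamma$. Then
$$\partial_t(fe)+\operatorname{div}(fj)+B=-fqu\,Lu, \tag{5}$$
where
$$B=(f_r-f_t)e_1+\Big(\frac{2f}r-f_r-f_t\Big)e_2+\Big(\frac{(p-1)f}r-f_r-f_t\Big)e_3 .$$
For $r<R(t)$ we have $f_r=\gamma f/r$ and $|f_t|\le\gamma c_0f/r$. Hence all three coefficients in $B$ are nonnegative everywhere, and
$$B\ge c\,fe/r\quad\text{for }r<R(t). \tag{6}$$
No term arises at $x=0$ in (5), because $e$ is integrable by Hardy's inequality and $f=o(r)$. Define
$$I_R(t)=\int\min(1,r/R)^\gamma e\,dx .$$

The origin may be replaced by any other centre. We use this as follows.

**Three centres.** Fix three non-collinear points $x_i$. Near any point, two of the vectors $x-x_i$ are linearly independent. There $\partial u$ is a linear combination, with bounded coefficients, of $u$ and the quantities $Lu,\nabla_\perp u$ formed with these two centres.

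Until the end of Section 5, assume the hypotheses of Theorem 1. Choose $\gamma$ with
$$\frac{7-p}2<\gamma<\min(2,\beta-1),\qquad\text{so that}\quad \kappa:=\gamma-1>\frac{5-p}2 .$$
Then $r^\gamma q\in L^\infty L^3$, so
$$\int|fqu\,Lu|\,dx\le CR(t)^{-\gamma}. \tag{7}$$
Integrate (5) over $0\le\tau\le t$ with the shrinking scale $R+c_0(t-\tau)$. This gives the basic estimate
$$I_R(t)\le I_{R+c_0t}(0)+CR^{-\kappa}. \tag{8}$$
By dominated convergence, $I_R(0)\to0$ as $R\to\infty$. Therefore
$$\lim_{R\to\infty}\sup_{t\ge0}I_R(t)=0,\qquad \limsup_{t\to\infty}I_R(t)\le CR^{-\kappa}. \tag{9}$$

**Lemma 4.** *Let $t_n\in T\mathbb N$ tend to infinity, and let $u_n=u(t_n+\cdot)$. Along a subsequence,*
$$u_n\to U\ \text{ in }C_{\rm loc}(\mathbb R;L^{p+1}),\qquad \partial u_n\to\partial U\ \text{ in }C_{\rm loc}(\mathbb R;L^2_{\rm loc}).$$
*Here $U$ solves (1), has bounded energy on $\mathbb R$, and satisfies*
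$$I^U_R(t)\le CR^{-\kappa}\qquad(t\in\mathbb R,\ R>0). \tag{10}$$

We call such a $U$ a *limit solution*.

*Proof.* By (F1) and weak compactness we may assume that $\vec u_n(s_n)\rightharpoonup\vec U(s)$ whenever $s_n\to s$, where $U$ is a solution in the class of (F1). Lower semicontinuity and (9) give (10).

Let $s_n\to s$, $\tau<s$ and $R(t)=1+c_0(s-t)$. Integrate (5) for $u_n$ on $[\tau,s_n]$ and for $U$ on $[\tau,s]$. The source integrals converge, since $qu_n(t)\to qU(t)$ strongly in $L^2$ and $Lu_n(t)\rightharpoonup LU(t)$. The integral of $B$ is weakly lower semicontinuous. Hence
$$\limsup_n I_1^{u_n}(s_n)-I_1^U(s)\le\limsup_n I^{u_n}_{R(\tau)}(\tau)\le CR(\tau)^{-\kappa}.$$

Let $\tau\to-\infty$. By uniform convexity, $Lu_n(s_n)$ and $\nabla_\perp u_n(s_n)$ converge strongly in $L^2$, and $u_n(s_n)$ in $L^{p+1}$, for the measure $\min(1,r)^\gamma dx$. Using three centres completes the proof. ∎

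## 3. Global compactness for $p=5$

**Lemma 5.** *If $p=5$, there is a free wave $u_L$ such that $\{\vec u(t)-\vec u_L(t):t\ge0\}$ is precompact in $\mathcal H$.*

*Proof.* In this proof only, continue $u$ to $t<0$ as a free wave. Thus $\Box u=F:=-1_{t>0}(qu+u^5)$.

Let $\Gamma_s=\{|x|>|t-s|\}$. Since $\beta>2$, the potentials $q1_{\Gamma_s}$ are bounded in $L^1L^3\cap L^{5/4}L^{5/2}$. By (F1) and finite speed of propagation, $\|u\|_{L^4L^{12}(\Gamma_s\cap\{t>0\})}$ is bounded uniformly in $s\ge0$. By (2), $1_{\Gamma_s}F$ is bounded in $L^1L^2$. By (2) and (9), as $K\to\infty$,
$$\sup_{s\ge0}\|1_{\Gamma_s}F\|_{L^1L^2(|t-s|>K)}\le CK^{2-\beta}+C\sup_{t\ge0}\|u(t)\|_{L^6(|x|>K)}\longrightarrow0. \tag{11}$$

For each $s\ge0$ we have $1_{|x|>t-s}F\in L^1L^2$. So there is a free wave $w_s$ with $\|\partial(u-w_s)(t)\|_{L^2(|x|>t-s)}\to0$ as $t\to+\infty$. The restrictions of $G_{w_s}$ to $(-\infty,s)\times S^2$ are consistent and uniformly bounded in $L^2$. By (F2) they define a free wave $u_L$. The difference $z=u-u_L$ satisfies
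$$\lim_{t\to+\infty}\|\partial z(t)\|_{L^2(|x|>t-s)}=0,\qquad \limsup_{t\to-\infty}\|\partial z(t)\|_{L^2(|x|>s-t)}\le\varepsilon(s),$$
where $\varepsilon(s)=\|\partial z(0)\|_{L^2(|x|>s)}\to0$ as $s\to\infty$.

Let $\tau_n\to\infty$. Apply (F3) to the free wave with data $\vec z(\tau_n)-\vec z(\tau_m)$. The energy inequality in $\Gamma_0$ gives
$$\|\vec z(\tau_n)-\vec z(\tau_m)\|_{\mathcal H}\lesssim\varepsilon(\tau_n)+\varepsilon(\tau_m)+\|F(\tau_n+\cdot)-F(\tau_m+\cdot)\|_{L^1L^2(\Gamma_0)}.$$
Along a subsequence, $\tau_n$ converges modulo $T$, and $u(\tau_n+\cdot)$ converges in $C_{\rm loc}(\mathbb R;L^6)$ by Lemma 4. By (2), $F(\tau_n+\cdot)$ then converges in $L^1_{\rm loc}L^2$. With (11), this shows that $\vec z(\tau_n)$ is Cauchy. ∎

Since $\vec u_L(t)\rightharpoonup0$, every limit solution takes its values in the compact closure of this set.

## 4. Limit solutions do not radiate

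Define
$$\mathcal GF(t,x)=\frac1{4\pi}\int\frac{F(t-|x-y|,y)}{|x-y|}dy,\qquad \mathcal RF(s,\theta)=\int F(s+y\cdot\theta,y)\,dy\quad(\theta\in S^2).$$
Call a function $U$ on $\mathbb R^{1+3}$ *nonradiating* if, with $F=-qU-|U|^{p-1}U$,
$$|U|\le C\langle x\rangle^{-1},\qquad U=\mathcal GF,\qquad \partial_s\mathcal RF=0 .$$
From now on $\delta>0$ is a sufficiently small irrational number. The first condition gives $|F|\le C\langle x\rangle^{-3-\delta}$, so $\mathcal RF$ is defined.

**Proposition 6.** *Every limit solution is nonradiating.*

*Proof.* Given $(t,x)$, write $[g](y)=g(t-|x-y|,y)$ and $\nu=(y-x)/|y-x|$. Let $A_1=\{|y|<2\}$, and $A_R=\{R\le|y|<2R\}$ for dyadic $R\ge2$. The estimates below are uniform and hold for almost every $(t,x)$.

**Step 1: fluxes.** We claim
$$\int_{A_R}[|U|^{p+1}]\,dy\le C,\qquad \int_{A_R}(1+\hat y\cdot\nu)[|U|^{p+1}]\,dy\le CR^{-\kappa}. \tag{12}$$
The part of the backward cone above $A_R$ lies in a time interval of length at most $4R$. We integrate over the solid cone in that interval.

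For the first bound use the usual energy identity, with a spatial cutoff to $\langle y\rangle\sim R$. The errors are $O(R\cdot R^{-1})+O(R\cdot R^{1-\beta})$. This uses only bounded energy and applies equally to forward cones. For the second bound use (5) with constant scale $R$, together with (4), (7) and (10). The case $R=1$ follows from the first bound.

Let $\mathcal G_\eta$ be the part of $\mathcal G$ with $|y-x|\le\eta\le1$. Use $|qU|\le|U|^p+|q|^{p/(p-1)}$, apply Hölder's inequality and (12) on each $A_R$, and sum over $R$. We obtain
$$\mathcal G|F|\le M_\eta+2\mathcal G_\eta|U|^p,\qquad M_\eta=C\eta^{-(p-2)/(p+1)}. \tag{13}$$

For $p=5$ we can take $M_\eta=o(\eta^{-1/2})$. Indeed, by Lemma 5 and the energy identity, $\int_{|y-x|<\eta'}[U^6]\le\epsilon(\eta')$ with $\epsilon(\eta')\to0$ as $\eta'\to0$. So the region $|y-x|>\eta$ contributes at most $C\epsilon(\eta')^{5/6}\eta^{-1/2}+C\eta'^{-1/2}$. In all cases we may therefore arrange that
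$$M_\eta\to\infty,\qquad \eta^2M_\eta^{p-1}\to0\qquad(\eta\to0). \tag{14}$$

**Step 2: $U=\mathcal GF$.** Let $\varphi\in C_c^\infty(\mathbb R^{1+3})$, and let $\Phi=\mathcal G^*\varphi$ be the advanced solution of $\Box\Phi=\varphi$. The operator $\partial_r+1/r$ is skew-symmetric, so Green's formula gives
$$\iint_{t>-\tau}(U\varphi-F\Phi)=\int(\Phi\,LU-U\,\underline L\Phi)(-\tau,x)\,dx .$$
At time $-\tau$, $\Phi$ is supported in $|r-\tau|\le C$, with $\Phi=O(\tau^{-1})$ and $\underline L\Phi=O(\tau^{-2})$. The first term on the right tends to zero by (10). The second is $O(\tau^{-1/3})$ by the $L^6$ bound on $U$. By (13), $F\Phi$ is integrable. Letting $\tau\to\infty$ proves the claim.

**Step 3: $U$ is bounded.** Let $w=(|U|-2M_\eta)_+$. Since $\mathcal G_\eta1=\eta^2/2$, (13) and (14) give $w\le C\mathcal G_\eta(w^p)$ for small $\eta$. Put
$$N_\eta=\sup_{|J|=\eta}\|w\|_{L^p(J;L^{2p})},$$
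where $J$ runs over time intervals. Strichartz estimates give $N_\eta\le CN_\eta^p$.

Also $N_\eta\to0$ as $\eta\to0$. For $p<5$ this follows from (F1) and Hölder's inequality in time. For $p=5$ it follows from (2), because precompactness gives $\|w\|_{L^\infty L^6}\to0$. Hence $w=0$ for small $\eta$.

**Step 4: decay.** We claim
$$\int_{A_R}\frac{[\,|q|+|U|^{p-1}]}{|y-x|}dy\le CR^{-\delta}\min\Big(1,\frac R{|x|}\Big). \tag{15}$$
The term with $q$ is immediate. Step 3 handles $R=1$ and the region $|y-x|<1/R$.

For the rest, put $W=1+R^\kappa(1+\hat y\cdot\nu)$. By (12), $\int_{A_R}W[|U|^{p+1}]\le C$. By Hölder's inequality the remaining integral is at most $CJ^{2/(p+1)}$, where
$$J=\int_{A_R\cap\{|y-x|>1/R\}}W^{-\frac{p-1}2}|y-x|^{-\frac{p+1}2}dy .$$
We have $1+\hat y\cdot\nu\ge\frac12|\hat y\times\nu|^2$. Since $p>3$, we also have
$$\int_{S^2}(1+R^\kappa|\hat x\times\theta|^2)^{-\frac{p-1}2}d\theta\le CR^{-\kappa}.$$
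There are three cases.

- If $|x|\le R$, then $\hat y\cdot\nu\ge0$, so $W\ge R^\kappa$.
- If $R\le|x|\le4R$, then $|\hat y\times\nu|\ge\frac12|\hat x\times\nu|$. Use polar coordinates about $x$.
- If $|x|\ge4R$, then $|\hat y\times\nu|\ge\frac12|\hat x\times\hat y|$. Use polar coordinates about $0$.

In each case
$$J\le CR^{\frac{5-p}2-\kappa}(\log R)\min(1,R/|x|)^{\frac{p+1}2}.$$
As $\kappa>(5-p)/2$, this proves (15).

Suppose $|U|\le C\langle x\rangle^{-\sigma}$ with $\sigma+\delta\ne1$. Summing (15) in $U=\mathcal GF$ gives $|U|\le C\langle x\rangle^{-\min(1,\sigma+\delta)}$. Starting from $\sigma=0$, finitely many steps give $|U|\le C\langle x\rangle^{-1}$.

**Step 5: $\partial_s\mathcal RF=0$.** Let $\varphi\in C_c^\infty(\mathbb R\times S^2)$ and $\Phi(t,r\theta)=\varphi(t-r,\theta)/r$. Then $L\Phi=0$ and $\Box\Phi=O(r^{-3})$. For large $t$ set
$$\omega_v(t)=\int(\Phi v_t-v\Phi_t)\,dx=\int\Phi\,\underline Lv\,dx .$$
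With $u_n$ as in Lemma 4, Green's formula and the $L^6$ bound give
$$|\omega_{u_n}'(t)|\le Ct^{-4/3}+Ct^{-1}\int_{|r-t|\le C}|u_n|^pdx .$$
By the first bound in (12) for forward cones, $\int_R^{2R}\int_{|r-t|\le C}|u_n|^{p+1}dx\,dt\le C$. Hölder's inequality and a dyadic sum show that $\omega_{u_n}(\infty)$ exists and that
$$|\omega_{u_n}(t)-\omega_{u_n}(\infty)|\le Ct^{-1/4}\quad\text{uniformly in }n .$$

After passing to a sparse subsequence, the functions $\Phi(t-t_n)$ have disjoint supports and equal $L^2$ norms. Apply Bessel's inequality to $\underline Lu(t)$ and finitely many of them, and let $t\to\infty$. This gives $\sum_n|\omega_{u_n}(\infty)|^2<\infty$. Letting $n\to\infty$ above, we get $|\omega_U(t)|\le Ct^{-1/4}$.

On the other hand,
$$\omega_U(t)=\int\Phi\,LU\,dx-2\iint rU(t,r\theta)\,\varphi_s(t-r,\theta)\,dr\,d\theta ,$$
and the first term tends to zero by (10). By Steps 2 and 4,
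$$rU(s+r,r\theta)\to\tfrac1{4\pi}\mathcal RF(s,\theta)\quad\text{weak-* in }L^\infty(\mathbb R\times S^2)\text{ as }r\to\infty .$$
Indeed, the region $|y|>r/2$ contributes $O(r^{-\delta})$, and dominated convergence applies to the rest after testing with a smooth function. Averaging $\omega_U$ over $[\tau,\tau+1]$ and letting $\tau\to\infty$ gives $\iint\mathcal RF\,\varphi_s=0$. ∎

## 5. Rigidity

Static multipoles do not radiate, so absence of radiation alone cannot improve decay. The last hypothesis of the next lemma excludes them.

**Lemma 7.** *Let $N\ge1$ be an integer, $N<\sigma<N+1$ and $h>0$. Suppose that $\mathcal RH=0$ and*
$$\Big|\sum_{i=0}^{n-1}H(t+ih,y)\Big|\le\langle y\rangle^{-\sigma-2}\qquad\text{for all }n\ge1 .$$
*Then $|\mathcal GH|\le C_\sigma\langle x\rangle^{-\sigma}$, with $C_\sigma$ independent of $h$.*

*Proof.* Mollification in $t$ preserves the hypotheses. So we may assume that $H$ is smooth in $t$, with all time derivatives $O(\langle y\rangle^{-\sigma-2})$.

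**Moments.** Let $Y$ be a homogeneous harmonic polynomial of degree $l<N$. The Funk–Hecke and Rodrigues formulas give
$$\int_{S^2}g(y\cdot\theta)Y(\theta)\,d\theta=\frac{2\pi}{2^ll!}\,Y(y)\int_{-1}^1g^{(l)}(\mu|y|)(1-\mu^2)^ld\mu. \tag{16}$$
Define
$$M_Y(t)=\int\!\!\int_{-1}^1H(t+\mu|y|,y)\,Y(y)(1-\mu^2)^l\,d\mu\,dy .$$
This converges and is bounded, since $l+1<\sigma$. By (16), $\mathcal RH=0$ implies $M_Y^{(l)}=0$. So $M_Y$ is constant. The sums $\sum_{i<n}M_Y(t+ih)$ are bounded in $n$, so $M_Y=0$.

For $a\in C_c^\infty(\mathbb R)$ put
$$W_{a,Y}(t,y)=Y(y)\int_{-1}^1a(t-\mu|y|)(1-\mu^2)^ld\mu .$$
By (16) this is a superposition of plane waves, hence a smooth free wave. Near $y=0$ it equals $c_l\,a(t)Y(y)+O(|y|^{l+1})$ with $c_l>0$. Moreover
$$\iint HW_{a,Y}=\int aM_Y=0,\qquad \|W_{a,Y}(\cdot,y)\|_{L^1_t}\le C|y|^l. \tag{17}$$

The conclusion is obvious for $|x|\le1$. The conditions $\mathcal RH=0$, $M_Y=0$ and $|H|\le|y|^{-\sigma-2}$ are invariant under rotations, time translations and $H\mapsto\lambda^{\sigma+2}H(\lambda\,\cdot)$. It therefore suffices to bound $\mathcal GH(0,x)$ for one unit vector $x$, using only these conditions.

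**A kernel that is smooth near $y=0$.** Choose $\chi\in C^\infty(S^2)$ equal to 1 near $x$ and to 0 near $-x$. With $z=y-x$, define a distribution $K_y$ in the time variable by
$$\langle K_y,g\rangle=\frac{g(-|z|)}{|z|}+\frac1{2\pi}\int_{S^2}\chi(\theta)g'(z\cdot\theta)\,d\theta .$$
Since $\mathcal RH=0$, we have $4\pi\mathcal GH(0,x)=\int\langle K_y,H(\cdot,y)\rangle dy$.

Let $\bar\chi(\mu,\hat z)$ be the mean of $\chi$ over the circle $\theta\cdot\hat z=\mu$. Integration by parts in $\mu$ gives
$$|z|\langle K_y,g\rangle=\chi(\hat z)g(|z|)+(1-\chi(-\hat z))g(-|z|)-\int_{-1}^1\partial_\mu\bar\chi(\mu,\hat z)\,g(\mu|z|)\,d\mu .$$
As $|\partial_\mu\bar\chi|\le C(1-\mu^2)^{-1/2}$, $K_y$ is a measure of total variation at most $C/|z|$.

For small $|y|$ the first two terms vanish, and $\partial_\mu\bar\chi=0$ near $\mu=\pm1$. There $K_y=k(t,y)dt$, with $k$ smooth and compactly supported in $t$. Also $\Box k=0$, because $K$ is a fundamental solution with pole at $(0,x)$, up to a constant factor, plus plane waves.

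**Removing the Taylor polynomial.** If a smooth free wave vanishes to order $l$ on $y=0$, its Taylor term of degree $l$ in $y$ is harmonic. That term can be cancelled by finitely many $W_{a,Y}$. Doing so for $l=0,\dots,N-1$ gives a finite sum $W$ of such waves with
$$\|K_y-W(\cdot,y)dt\|_{\rm TV}\le C\begin{cases}|y|^N,&|y|\text{ small},\\ |y-x|^{-1}+|y|^{N-1},&\text{otherwise.}\end{cases}$$
By (17), subtracting $W$ does not change the formula for $\mathcal GH(0,x)$. The last bound is integrable against $|y|^{-\sigma-2}dy$, because $N<\sigma<N+1$. ∎

The next lemma is a variant of [AS, Theorem 1.1]. We prove it at the regularity we need.

**Lemma 8.** *Suppose $\langle x\rangle^Nv\in L^\infty(\mathbb R^{1+3})$ for all $N$, and $\Box v\in L^\infty$. Let $a\ge0$. If $|\Box v|\le C\langle x\rangle^{-2-\delta}|v|$ for $|x|>a$, then $v=0$ for $|x|>a$.*

*Proof.* On $\mathcal D=\{|x|>|t|\}$ put $e^{2\xi}=|x|^2-t^2$. Then $\mathcal D=\mathbb R_\xi\times S$ with $S=\{|x|^2-t^2=1\}$, and $dt\,dx=e^{4\xi}d\xi\,dS$. With $w=e^\xi v$,
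$$e^{3\xi}\Box v=(-\partial_\xi^2+D)w,$$
where $D$ is a symmetric differential operator on $S$, independent of $\xi$. Norms below are in $L^2(d\xi\,dS)$.

Let $\phi(0)=0$ and $\phi'=2+\tanh(\delta\xi)$. Then $\phi''\ge\delta e^{-2\delta|\xi|}$ and $|\phi''''|\le C\phi''$. Conjugation by $e^{\lambda\phi}$ turns $-\partial_\xi^2+D$ into $P_1+P_2$, where
$$P_1=-\partial_\xi^2-\lambda^2\phi'^2+D,\qquad P_2=2\lambda\phi'\partial_\xi+\lambda\phi'' .$$
For test functions $g$,
$$2\langle P_1g,P_2g\rangle=\int4\lambda\phi''g_\xi^2+(4\lambda^3\phi'^2\phi''-\lambda\phi'''')g^2 .$$
So for large $\lambda$ and $v\in C_c^\infty(\mathcal D)$,
$$c\lambda^{3/2}\|e^{\lambda\phi-\delta|\xi|}w\|\le\|e^{\lambda\phi}e^{3\xi}\Box v\|. \tag{18}$$

The weight vanishes to high order on the cone and grows polynomially at infinity. By cutting off, (18) extends to smooth $v$ that decay rapidly in $x$ with all derivatives, uniformly in $t$. By mollification and dominated convergence it extends to our $v$.

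Where $e^\xi>a$ we have $|e^{3\xi}\Box v|\le Ce^{-\delta|\xi|}|w|$, since $e^\xi\le|x|$. This part of the right side of (18) is absorbed for large $\lambda$. If $a=0$, then $v=0$ on $\mathcal D$. If $a>0$, the remaining part is $O(e^{\lambda\phi(\log a)})$, and letting $\lambda\to\infty$ gives $v=0$ where $e^\xi>a$. Time translation finishes the proof. ∎

**Proposition 9.** *Let $U$ be nonradiating, $h>0$ and $a\ge0$. If $q(t+h,x)=q(t,x)$ for $|x|\ge a$, then $U(t+h,x)=U(t,x)$ for $|x|>a$.*

*Proof.* For $k\ge1$ let $v_k=U(\cdot+kh)-U$ and $F_k=F(\cdot+kh)-F$, the shifts being in time. Then $v_k=\mathcal GF_k$, $\mathcal RF_k=0$, and
$$|F_k|\le C\langle x\rangle^{-2-\delta}|v_k|+C1_{|x|<a},\qquad \sum_{i<n}F_k(\cdot+ikh)=F_{nk}.$$
Suppose $\sup_k|v_k|\le C\langle x\rangle^{-\sigma}$, where $\sigma\ge1$ and $\sigma+\delta\notin\mathbb N$. Lemma 7, with step $kh$, gives $\sup_k|v_k|\le C'\langle x\rangle^{-\sigma-\delta}$.

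We start at $\sigma=1$. Since $\delta$ is irrational, the iteration never stops, and $v_1$ decays faster than every power. Lemma 8 now applies to $v_1$. ∎

**Proof of Theorem 1.** By Propositions 6 and 9, with $h=T$ and $a=0$, every limit solution belongs to $\mathcal P$.

Given $\tau_n\to\infty$, write $\tau_n=t_n+s_n$ with $t_n\in T\mathbb N$ and, along a subsequence, $s_n\to s$. Lemma 4 gives the convergence in (a) along a further subsequence. If $p=5$, then $\vec u(\tau_n)-\vec u_L(\tau_n)$ converges weakly to $\vec U(s)$, hence strongly by Lemma 5. Since $\vec U(\tau_n)=\vec U(s_n)$ and the sequence was arbitrary, (a) and (b) follow.

If $q$ is static, $E+\frac12\int qu^2$ is conserved and $|\int qu^2|\le CE^{2/(p+1)}$. So $E$ is bounded. Each $U\in\mathcal P$ is its own limit solution, hence nonradiating. Proposition 9 applies with every $h$, so $U$ is static. ∎

## 6. Proof of Theorem 2

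### Parts (a) and (b)

Take $\gamma=3/2$ and $R(t)\ge2\rho$. By Young's inequality and (6),
$$|fqu\,Lu|\le\tfrac12B+Cf1_{r\le\rho}.$$
So (5) gives, with $C$ independent of $u$,
$$I_{R(t_2)}(t_2)+\tfrac12\int_{t_1}^{t_2}\!\!\int B\le I_{R(t_1)}(t_1)+C\int_{t_1}^{t_2}R(t)^{-3/2}dt. \tag{19}$$
A shrinking scale gives $I_{2\rho}(t)\le I_{2\rho+c_0t}(0)+C$. Using three centres, and enlarging $\rho$ accordingly, we get the first bound in (a). The second follows from $E'=-\int quu_t$.

For (b), fix $t_1\ge0$ and take the growing scale $R(t)=2\rho+c_0(t-t_1)$. By (19) and (6),
$$\int_{t_1}^\infty\frac1{R}\int_{R/2<r<R}e\,dx\,dt\le C_u,$$
uniformly in $t_1$.

Let $\tilde e=\frac14\big((Lu)^2+(\underline Lu)^2\big)+e_2+e_3$, so that $\int\tilde e=E$. Subtracting from (3) its time reversal gives
$$\partial_t\tilde e+\operatorname{div}\Big(\tfrac14\big((\underline Lu)^2-(Lu)^2\big)\hat x-u_t\nabla_\perp u\Big)=-quu_t .$$
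Let $\chi$ be smooth and nondecreasing, equal to 0 on $[0,\frac12]$ and to 1 on $[1,\infty)$. Then
$$\frac d{dt}\int\chi\Big(\frac rR\Big)\tilde e=\int\frac{\chi'}R\Big(\frac{(\underline Lu)^2-(Lu)^2}4-\frac{c_0r}R\tilde e\Big)\ge-\frac CR\int_{R/2<r<R}e,$$
because the coefficient of $(\underline Lu)^2$ is nonnegative. Together with the local energy bound and Hardy's inequality, this gives $E(t)\ge E(t_1)-C_u'$ for all $t\ge t_1\ge0$. This proves (b).

### An exterior construction, and part (c)

For radial functions put $\psi=ru$, $s=t-r$ and $v=t+r$. Let $s_0<-\rho$ and $D=\{s\le s_0,\ t\ge0\}$. In $D$ we have $q=0$, $r\ge v/2$ and $v\ge|s|$. Consider
$$\psi=\psi^0-\frac14\int_s^{s_0}\!\!\int_v^\infty r^{1-p}|\psi|^{p-1}\psi\,dv'\,ds', \tag{20}$$
where $\psi^0\in C^1$, $\psi^0_{sv}=0$ and $|\psi^0|\le C(1_{s\ge s_0-1}+v^{-1})$.

For $|s_0|$ large, (20) is a contraction on the ball $\sup v^{2/3}|\psi-\psi^0|\le1$. Indeed, on this ball the integral is $O(1/v)$, and its Lipschitz constant is $O(1/|s_0|)$. The fixed point gives a solution of (1) in $D$, and equals $\psi^0$ on $s=s_0$. Moreover $\psi-\psi^0$ and its first derivatives are $O(1/v)$. So they are bounded in $L^2(dr)$, uniformly for $t\ge0$.

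Since $s=s_0$ is characteristic, continuous gluing across it produces solutions. For (c), take $\psi^0=g(s-s_0)$ with $0\ne g\in C_c^\infty(-1,0)$, and extend $\psi$ by zero to $s>s_0$.

### Part (d)

Call a function *antiperiodic* if it changes sign under $t\mapsto t+\pi$.

**Step 1: a linear outgoing wave.** Choose a smooth $V\ge0$ with $V=0$ near $r=0$ and $V=2$ for $r\ge r_1$. We require that the solution $z_0$ of $z''=(V-1)z$ equal to $e^{-r}$ for $r\ge r_1$ vanishes at $0$. A translation of a smooth step function achieves this, since solutions oscillate where $V=0$.

Let $\chi\ge0$ be smooth, equal to 1 on $(-\infty,0]$ and to 0 on $[1,\infty)$. Solve $z''=(2\chi-1)z$ with $z=e^{-ir}$ for $r\ge1$. For $r\le0$ we have $z=\alpha e^{-r}+\alpha'e^r$, and $\alpha\ne0$ because $\operatorname{Im}(\bar zz')=-1$. For large $\ell$, the function $z_\ell(r)=\alpha^{-1}e^{-\ell}z(r-\ell)$ equals $e^{-r}+O(e^{-2\ell})$ in $C^\infty(J)$, where $J=[r_1,r_1+1]$.

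Use a fixed cutoff inside $J$ to pass from $z_0$ on the left to $z_\ell$ on the right. Call the result $Z$. Off $J$ set $\psi_0=\operatorname{Re}(Ze^{it})$. On $J$ write $Z=e^{b-i\theta}$ and set
$$\vartheta=t-\theta(r),\qquad c=\frac{\theta''+2b'\theta'}{4(1-\theta'^2)},\qquad P=b+c\sin2\vartheta,\qquad\psi_0=e^{P}\cos\vartheta .$$
Near the ends of $J$ we have $Z''=Z$, hence $c=0$. So $\psi_0$ is smooth. On $J$, differentiation gives
$$\begin{aligned}e^{-P}(\partial_r^2-\partial_t^2)\psi_0={}&(P_{rr}+P_r^2-P_{tt}-P_t^2+1-\theta'^2)\cos\vartheta\\&+\big(4c(1-\theta'^2)(1+\cos2\vartheta)+2c'\theta'\sin2\vartheta\big)\sin\vartheta .\end{aligned}$$
The right side is divisible by $\cos\vartheta$. Thus $q_0=(\partial_r^2-\partial_t^2)\psi_0/\psi_0$ is smooth and $\pi$-periodic. It equals $V$ to the left of $J$, $2+O(e^{-2\ell})$ on $J$, and $2\chi(r-\ell)$ to the right. Fix $\ell$ so that $q_0\ge1$ on $J$.

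The function $U_0=\psi_0/r$ is antiperiodic and solves $(\Box+q_0)U_0=0$. For large $r$, $\psi_0$ is a nonzero function of $t-r$.

**Step 2: the nonlinear wave.** Let $F$ be radial and antiperiodic, and let $\tilde F$ be its antiperiodic time primitive. Then
$$r\,\mathcal GF(t,r)=\frac12\int_0^\infty r'\big(\tilde F(t-|r-r'|,r')-\tilde F(t-r-r',r')\big)dr'. \tag{21}$$
In particular $U_0+\mathcal G(q_0U_0)=0$, since this is an antiperiodic radial free wave with no incoming part.

Let $X$ be the space of continuous radial antiperiodic $U$ with $\langle x\rangle^{3/4}U\to0$ at infinity, with the weighted supremum norm. Let $\zeta$ range over smooth radial $\pi$-periodic functions supported in $J$. By (21),
$$\Psi(U,\zeta,\epsilon)=U+\mathcal G\big((q_0+\zeta)U+\epsilon|U|^{p-1}U\big)$$
is a $C^1$ map into $X$. The operator $\mathcal Gq_0$ gains a derivative away from $r=0$, and $q_0$ vanishes near $r=0$. So its square is compact, and $I+\mathcal Gq_0$ is Fredholm.

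We claim that $D_{U,\zeta}\Psi(U_0,0,0)$ is onto. Let a radial antiperiodic measure $\Lambda$ annihilate its range, and put $w=\mathcal G^*\Lambda$. Then $\Lambda=-q_0w$, and $wU_0=0$ over the interior of $J$. By (21), $w$ is a locally bounded function for $r>0$, so $w=0$ over $J$. Now $rw$ solves a one-dimensional wave equation with potential $q_0$. Uniqueness with $r$ as the evolution variable gives $w=0$ for $r>0$. Hence $\Lambda=0$.

Finitely many directions $\zeta$ suffice for surjectivity. The implicit function theorem gives, for small $\epsilon>0$, a zero $(U,\zeta,\epsilon)$ of $\Psi$ near $(U_0,0,0)$. Then $q=q_0+\zeta\ge0$ is smooth, and $\epsilon^{1/(p-1)}U$ solves (1).

Put $\psi_*=r\epsilon^{1/(p-1)}U$. By (21), $\psi_*$ is bounded and $C^1$, so the source is $O(r^{-3})$. Using (21) again,
$$\psi_*=g(t-r)+O(1/r),\qquad(\partial_t+\partial_r)\psi_*=O(1/r).$$
Here $g$ is antiperiodic, and it is nonzero because $(U,\zeta,\epsilon)$ is close to $(U_0,0,0)$.

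**Step 3: finite energy.** Choose a large negative zero $s_0$ of $g$. Solve (20) with $\psi^0(s,v)=\psi_*(s_0,v)$, which is $O(1/v)$ together with its derivative. Glue the result to $\psi_*$ on $s\ge s_0$. This is a solution with data in $H^1\times L^2$.

Since $g$ is periodic and nonconstant, for large $t$,
$$E(t)\ge2\pi\int_0^t(\partial_r\psi_*)^2dr\ge c\,t,\qquad c>0. \qquad ∎$$

## 7. Proof of Theorem 3

### Part (a)

Let $\mathbb T=\mathbb R/T\mathbb Z$ and $3/p<\sigma<1$. Now let $X$ be the space of $U\in C(\mathbb T\times\mathbb R^3)$ with $\langle x\rangle^\sigma U\to0$ at infinity, normed by $\|U\|=\|\langle x\rangle^\sigma U\|_\infty$. Let $\mathcal N_q$ be the set of $T$-periodic nonradiating functions. By Proposition 6, $\mathcal P\subset\mathcal N_q$. We show that $\mathcal N_q=\{0\}$ for a residual set of $q$.

**Compactness.** Put $b=\langle x\rangle^{-(p-1)\sigma}$. The operator $\mathcal G$ maps sources $O(\langle x\rangle^{-p\sigma})$ to functions $O(\langle x\rangle^{-1})$. The contribution of $|y|>K$ tends to zero in norm as $K\to\infty$. Hence, for periodic measurable $g_n$ with $\|g_n\|\le1$:

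- $\mathcal G(bg_n)$ is precompact in $L^2_{\rm loc}$, by the energy inequality.
- If $g_n\to0$ in $L^2_{\rm loc}$, then $\|\mathcal G(b\,\mathcal G(b|g_n|))\|\to0$. Indeed, after spatial truncation this follows because $\mathcal G^2$ has the bounded kernel $\frac1{8\pi}1_{|x|<t}$.

So for continuous periodic $A$ with $|A|\le Cb$, the operator $(\mathcal GA)^3$ is compact on $X$. Thus $I+\mathcal GA$ is Fredholm of index zero.

Next suppose $q_n\to q$ uniformly, with supports in a fixed ball, and let $U_n\in\mathcal N_{q_n}$ be bounded in norm. A subsequence converges in $L^2_{\rm loc}$ to some $U\in\mathcal N_q$. We have $|U_n-U|\le C\mathcal G(b|U_n-U|)+o(1)\langle x\rangle^{-1}$. Iterating this inequality gives $\|U_n-U\|\to0$.

Applied to translates of one function, this shows $\mathcal N_q\subset X$. It also shows that
$$\mathcal B_n=\{q\in\mathcal Q:\ \text{some }U\in\mathcal N_q\text{ has }1/n\le\|U\|\le n\}$$
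is closed. It remains to show that $\mathcal B_n$ has empty interior. Potentials supported in some $|x|\le\rho'<\rho$ are dense in $\mathcal Q$. Fix one such $q_0$.

**Transversality.** Let $w_0=\cos(2\pi(t-x_1)/T)$. With $F=-qU-|U|^{p-1}U$, define the $C^1$ map
$$\Psi(U,q)=\Big(U-\mathcal GF,\ \int_{\mathbb T\times\mathbb R^3}Fw_0\Big)\in X\times\mathbb R .$$
It vanishes for $U\in\mathcal N_q$, because its second component is a nonzero-frequency Fourier coefficient of $\mathcal RF$. Its derivative in $U$ is Fredholm of index $-1$. We claim that at $q=q_0$ and $0\ne U\in\mathcal N_{q_0}$ the derivative becomes onto when variations $\zeta\in C_c^\infty(\mathbb T\times\{|x|<\rho\})$ of $q$ are included.

Let $(\Lambda,c)$ annihilate the range, where $\Lambda$ is a measure. Put $w=\mathcal G^*\Lambda-cw_0$ and $A=q_0+p|U|^{p-1}$. Then
$$\Lambda=-Aw,\qquad \Box w+Aw=0,\qquad Uw=0\ \text{ for }|x|<\rho .$$

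By Proposition 9, $U$ equals a static function $\phi(x)$ for $|x|>\rho'$. By Lemma 8 applied to $U$, $\phi\not\equiv0$. By elliptic unique continuation, $\phi$ is nonzero on some ball in the shell $\rho'<|x|<\rho$. So $w$ vanishes over that ball.

For $|x|>\rho'$ the coefficient $A$ is static. Each time Fourier coefficient of $w$ solves an elliptic equation there with bounded potential. Unique continuation gives $w=0$ for $|x|>\rho'$.

Thus $\Lambda$ has compact support, and the Fourier coefficients of $\mathcal G^*\Lambda$ tend to zero at infinity. This forces $c=0$. Then $w=(\mathcal G^*A)^2w$ is bounded and compactly supported in $x$. Lemma 8 gives $w=0$, so $\Lambda=0$. The claim follows.

**Conclusion.** The set $Z=\{U\in\mathcal N_{q_0}:1/n\le\|U\|\le n\}$ is compact. So finitely many variations $\zeta_1,\dots,\zeta_m$ give surjectivity on all of $Z$. We may take $\zeta_i\ge0$, since every variation is a difference of two nonnegative ones.

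Put $q_a=q_0+\sum a_i\zeta_i$. Near $Z\times\{0\}$, the zero set of $(U,a)\mapsto\Psi(U,q_a)$ is a $C^1$ manifold of dimension $m-1$. Its projection to $\mathbb R^m$ has measure zero. By compactness, this projection contains all small $a$ with $q_a\in\mathcal B_n$. So there are arbitrarily small $a$, with all $a_i\ge0$, such that $q_a\in\mathcal Q\setminus\mathcal B_n$.

Hence $\mathcal P=\{0\}$ off the meagre set $\bigcup_n\mathcal B_n$. The dichotomy follows from Theorems 1 and 2(b).

### Part (b)

Let $M$ be the linear period map on $\mathcal H$. Its spectrum outside the closed unit disc is discrete and nonempty. So there are an invariant splitting $\mathcal H=\mathcal H_+\oplus\mathcal H_-$ with $\mathcal H_+\ne0$, numbers $1<\lambda_-<\lambda_+$, and an equivalent norm such that
$$\|Mh_+\|\ge\lambda_+\|h_+\|,\qquad\|Mh_-\|\le\lambda_-\|h_-\| .$$
For small $\epsilon$, any sequence with
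$$\|d_{n+1}-Md_n\|\le\epsilon\|d_n\| \tag{22}$$
that starts in the open cone $\|h_+\|>\|h_-\|$ stays in it and grows exponentially.

For numbers $\epsilon_m>0$ to be chosen, let $S_{m,k}$ be the closed set of data with
$$\sup_{t\ge0}E(t)\le m,\qquad\sup_{t\ge kT}\|u(t)\|_{p+1}\le\epsilon_m .$$
By part (a), the union of these sets is exactly the set of data with bounded energy.

For a solution from $S_{m,k}$, the norm $\||u|^{p-1}\|_{L^{5/4}L^{5/2}}$ on each period after $kT$ is as small as we wish if $\epsilon_m$ is small. For $p=5$ this follows from (2) and (F1). For $p<5$ it follows from (F1) and $|u|^{p-1}\le C_\eta|u|^{2(p+1)/5}+\eta|u|^4$. By Strichartz estimates we can therefore choose $\epsilon_m$ so that, for any two such solutions, $d_n=\vec u_1(nT)-\vec u_2(nT)$ satisfies (22) for $n\ge k$.

Suppose $S_{m,k}$ has an interior point. The flow is a homeomorphism of the data space, and that space is dense in $\mathcal H$. So we can choose two such solutions with $d_k$ in the open cone. Then $d_n$ grows exponentially, which contradicts the energy bound.

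Thus every $S_{m,k}$ is nowhere dense. By Baire's theorem and Theorem 2(b), $E(t)\to\infty$ on a dense $G_\delta$ set. ∎
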